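\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{examples}[theorem]{Examples}
\setlist[enumerate,1]{label=\textit{\roman*)}}
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbf G}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}
\newcommand{\kq}{{\bar k}}\newcommand{\ad}{^{\rm ad}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Br}{Br}
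\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Res}{Res}

\title{Rational points on $k$-spherical varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Manin--Peyre conjecture, under a condition on the generic
stabilizer, for smooth projective varieties over a number field $k$ on
which a minimal parabolic $k$-subgroup of a reductive group has a dense
orbit. The group need not be split, and the variety need not be spherical
over $\kq$. The result covers all forms of spherical varieties with
connected generic Borel stabilizer, as well as varieties of arbitrarily
large complexity. It rests on the theory of anisotropic actions of Knop
and Kr\"otz, combined with the rigidity of unipotent flows.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective variety over a number field $k$ on which a
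connected reductive group $G$ acts with a dense orbit $X^\bullet$. Our aim
is to count the rational points of $X^\bullet$ with respect to an
anticanonical height $\mathsf H$. The conjecture of Manin \cite{FMT}, as
refined by Peyre \cite{Pe1,Pe2}, predicts that
\begin{equation}\label{eq:manin}
\#\{x\in X^\bullet(k)\mid\mathsf H(x)\le B\}\sim
\alpha\,\beta\,\tau\big(X(\A)^{\Br}\big)\,B(\log B)^{b-1},
\end{equation}
where $b$ is the rank of $\Pic X$ and the constant is recalled in Section
\ref{sec:height}.

We start from the work of Knop and Kr\"otz \cite{KK} on reductive group
actions over non-closed fields. There, a minimal parabolic $k$-subgroup
$P=MAN$ takes over the role of a Borel subgroup. The action of the
anisotropic group $M$ is never analyzed. It is controlled by Kempf's
theorem \cite{Ke}, which forces the orbits of rational points to be
closed. A variety with a dense $P$-orbit through a rational point is
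called \emph{$k$-spherical}. We use the anisotropy of $M$ in three ways:
\begin{itemize}[noitemsep]
\item the quotient $P(\A)^1/P(k)$ is compact, so no mass is lost when the
counting function is averaged over it;
\item the effective cone of $X$ is spanned by $P$-stable divisors;
\item all $P$-orbits of rational points are affine, which turns out to
exclude accumulating subvarieties.
\end{itemize}

Our main result, Theorem \ref{thm:manin}, establishes \eqref{eq:manin} and
the equidistribution of rational points for a $k$-spherical variety $X$ in
each of the following cases. Here $x$ is a rational point of the open
$P$-orbit.
\begin{enumerate}[label=(\alph*)]
\item The map $P\to Px$ has a rational section over $\kq$, and the image
of $G_x$ in each anisotropic $k$-simple factor of $G\ad$ is not a torus.
(The trivial group counts as a torus.)
\item A Borel subgroup of $G_\kq$ has a dense orbit in $X_\kq$, with
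connected stabilizers.
\end{enumerate}
The second half of (a) is empty if $G\ad$ has no anisotropic factor. We do
not assume that $X$ is Fano or that $G_x$ is reductive.

The conjecture has been studied for one family of $G$-varieties at a time.
It is known for flag varieties \cite{FMT}, toric varieties \cite{BT}, toric
bundles over flag varieties \cite{ST}, and wonderful compactifications of
adjoint groups \cite{STT,GMO}. Gorodnik and Oh \cite{GO} used unipotent
flows to treat stabilizers which are maximal semisimple subgroups, and
diagonally embedded stabilizers are considered in \cite{GTT,Ya}. The
closest work on general spherical varieties is that of Blomer, Br\"udern,
Derenthal and Gagliardi \cite{BBDG1,BBDG2}. By analytic methods, they
settle the split smooth spherical Fano threefolds over $\Q$ and further
split varieties of semisimple rank one. In the present paper the group and
the number field are arbitrary. In case (a), the codimension of a generic
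Borel orbit can be arbitrarily large (see Examples \ref{ex}).

We do not treat all $k$-spherical varieties. Some hypothesis is necessary,
since for disconnected stabilizers one may have to remove a thin set from
$X^\bullet(k)$ \cite{BBDG2}. The condition of a rational section also
occurs in the geometric study \cite{HTT}. If only the second half of (a)
fails, we obtain the order of magnitude in \eqref{eq:manin} but not the
constant (Remark \ref{rem:order}).

The proof takes place on a universal torsor $Z$ of $X$, as in Salberger's
work \cite{Sa}. We show that the dilated counting measures of $Z(k)$
converge to the Tamagawa measure $\mu$ of $Z(\A)$. This is a version of the
Hardy--Littlewood property of Borovoi and Rudnick \cite{BR}. The geometry
of $Z$ is described in Section \ref{sec:torsor}.

In Section \ref{sec:mean}, we deduce from Weil's mean value formula that a
limit $\nu$ of the counting measures, restricted to the open $P$-orbit, has
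average $\mu$ over a compact adelic quotient. It remains to show that $\nu$
is invariant under the adelic points of the derived group of $G$.

Section \ref{sec:factors} contains the central step: every equivariant map
from $(Z(\A),\nu)$ to the rational points of a $G$-variety takes its values
in the fixed points. The argument combines the affineness of $P$-orbits
with the Tur\'an--Kubilius inequality. The latter is used much as in
K\'atai's orthogonality criterion \cite{Ka}.

In Section \ref{sec:unipotent}, this result removes all intermediate
subgroups from Ratner's classification, and so gives invariance under most
simple factors of $G$. The other factors have type $\mathsf A_1$. They are
handled in Section \ref{sec:A1} with Hecke operators.

In Section \ref{sec:height}, we descend to $X$. We first count points with
respect to all heights at once, as proposed by Peyre \cite{Pe3} and
carried out for toric varieties by Bongiorno (see \cite{Bon}). Then
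\eqref{eq:manin} follows by integration.

\section{Notation}\label{sec:notation}

The number field $k$ has algebraic closure $\kq$ and ring of adeles $\A$.
We fix one archimedean place $\infty$. The Haar measures on the fields
$k_v$ are chosen so that $\A/k$ and almost all $\cO_v$ have volume one. For
finite $v$, the residue field has $q_v$ elements. The letter $\Sigma$
denotes a finite set of places, containing the archimedean ones, outside of
which all objects under discussion have good reduction. A subscript or
superscript $\Sigma$ refers to the places inside or outside of $\Sigma$.

Radon measures carry the vague topology. A \emph{test function} on the
adelic points of a variety $Z$ is a product $\Phi=\prod_v\Phi_v$ of
non-negative continuous functions with compact support, such that $\Phi_v$
is the indicator function of $Z(\cO_v)$ for $v\notin\Sigma$.

Let $R$ be a connected linear group with geometric character group
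$\Xi(R)$. We write $R'$ for the common kernel of $\Xi(R)$. This is the
subgroup generated by the unipotent elements. We call $R'$ \emph{simply
connected} if its semisimple quotient is, which amounts to
$\Pic R_\kq=0$. If $R$ is defined over $k$, then $R(\A)^1$ is the common
kernel of the $|\chi|$, where $\chi$ runs over the $k$-characters. Put
\[
\fa_R:=R(\A)/R(\A)^1,\qquad[R]:=R(\A)^1/R(k).
\]
Then $\fa_R$ is a real vector space onto which $R(k_\infty)$ surjects, and
$[R]$ carries an invariant probability measure $dr$.

We fix a connected reductive $k$-group $G$ and a minimal parabolic
$k$-subgroup $P=MAN$, with $M$ anisotropic, $A$ a split torus and $N$
unipotent. The spaces $[P]$ and $[P']$ are compact \cite{Bor}. We need two
results from \cite{KK}.

\begin{proposition}[{\cite[Cor.~3.7 and Prop.~3.4]{KK}}]\label{prop:KK}\
\begin{enumerate}
\item If $M$ acts on an affine $k$-variety, then the orbit of each
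rational point is closed.
\item The quotient of $P$ by any $k$-subgroup is affine.
\end{enumerate}
\end{proposition}

We also use the following consequence of \cite[Prop.~B.5]{Zi}. Let a
locally compact second countable group act on standard Borel spaces
$\mathcal Y$ and $\mathcal Z$. Let $m$ be an invariant measure on
$\mathcal Y\times\mathcal Z$ whose projection to $\mathcal Z$ is
$\sigma$-finite. Then the conditional probability measures $m^z$ on
$\mathcal Y$ can be chosen to be equivariant on an invariant conull set. In
particular,
\begin{equation}\label{eq:stab}
\text{$m^z$ is invariant under the stabilizer of $z$, for almost all $z$.}
\end{equation}
Likewise, an almost everywhere invariant function has an invariant
representative.

\section{The universal torsor}\label{sec:torsor}

From now on, $X$ is a smooth projective $k$-spherical $G$-variety of
positive dimension. The open orbits of $P$ and $G$ are denoted by
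$X^\circ\subseteq X^\bullet$.

\begin{definition}
We call $X$ \emph{admissible} if it satisfies condition (a) or condition
(b) of the introduction.
\end{definition}

We assume that $X$ is admissible. In case (a) put $P_0:=P_\kq$, and in case
(b) let $P_0\subseteq P_\kq$ be a Borel subgroup. Torsors under connected
solvable $\kq$-groups are Zariski locally trivial. So in both cases $P_0$
has a dense orbit whose orbit map has a rational section.

Since $X$ is unirational, $\Pic X_\kq$ is a lattice. Let $T$ be the torus
with $\Xi(T)=\Pic X_\kq$, and let $\pi:Z\to X$ be a universal torsor with
$Z(\A)\ne\emptyset$. By \cite[Prop.~2.1.1]{CTS},
\begin{equation}\label{eq:ut}
\kq[Z]^*=\kq^*,\qquad\Pic Z_\kq=0.
\end{equation}
We regard $L\in\Pic X$ as a $k$-character of $T$. The sections of $L$ are
then the functions $F$ on $Z$ with $F(tz)=L(t)F(z)$.

We modify $G$ twice. A central extension by a torus makes $G'$ simply
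connected. Next, $G$ preserves the geometric isomorphism class of $Z$.
Therefore the automorphisms of the torsor lying over elements of $G$ form a
central extension of $G$ by $T$ (see \cite[Thm.~4.2]{Br}), and we replace
$G$ by this extension. Neither step changes $G\ad$ or the orbits in $X$.
The rational section persists, because torsors under $\kq$-tori are locally
trivial. Thus we may assume:
\begin{equation}\label{eq:setup}
\parbox{0.85\textwidth}{$G'$ is simply connected, $G$ acts on $Z$ and
contains $T$ in its center, and $P_0$ has a dense orbit in $Z_\kq$ whose
orbit map has a rational section.}
\end{equation}
Then $P'$ is simply connected too. The open orbits of $P$ and $G$ in $Z$
are $Y:=\pi^{-1}(X^\circ)$ and $Z^\bullet:=\pi^{-1}(X^\bullet)$.

By Proposition \ref{prop:KK}, $X^\circ$ is affine, so its complement is a
divisor. Let $\cD$ be the set of its $k$-irreducible components. For
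$D\in\cD$, choose a geometric component, with field of definition $k_D$.
By \eqref{eq:ut}, its preimage in $Z$ has an equation $f_D\in k_D[Z]$.
These functions define a morphism
\[
f=(f_D):Y\to C:=\prod_{D\in\cD}\Res_{k_D/k}\G_m .
\]
Its fibers are denoted by $Y_a$.

\begin{proposition}\label{prop:fibration}
Let $z\in Y(\kq)$.
\begin{enumerate}
\item For $R=P$ and $R=G$, the stabilizer $R_z$ is connected, and
$R_z\cap R'=R_z'$ is simply connected.
\item There is a $k$-homomorphism $\phi:P\to C$ with $f(ry)=\phi(r)f(y)$.
It induces an exact sequence $1\to P_z/P_z'\to P/P'\to C\to1$. In
particular, the fibers of $f$ are the $P'$-orbits.
\item If $a\in C(k)$ and $Y_a$ has points at all archimedean places, then
$Y_a(k)\ne\emptyset$. Moreover, $Y(k)\ne\emptyset$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work over $\kq$ for the first two parts. By \eqref{eq:setup}, the map
$R\to Rz$ has a rational section. So $R$ has an open subset of the form
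$Y_0\times R_z$. Hence $R_z$ is connected, and $\Pic R_z$ is a subquotient
of $\Pic R=0$. The cokernel of $\Xi(R)\to\Xi(R_z)$ embeds into
$\Pic(Rz)$, which vanishes by \eqref{eq:ut}. This gives
$R_z\cap R'=R_z'$.

By Rosenlicht's lemma, the kernel of $\Xi(P)\to\Xi(P_z)$ is
$\kq[Y]^*/\kq^*$. By \eqref{eq:ut}, the conjugates of the $f_D$ form a
basis of this group. This proves \textit{ii)}.

Thus $Y_a$ is homogeneous under the simply connected group $P'$, and its
stabilizers are connected and have no characters. Such a space has a
rational point as soon as it has points at the archimedean places
\cite[Prop.~3.4]{Bo}. Finally, each $f(Y(k_v))$ is open and non-empty, and
$C$ satisfies weak approximation. So some $a\in C(k)$ meets the condition.
\end{proof}

We fix $z_0\in Y(k)$ and put $S:=P_{z_0}$ and $H:=G_{z_0}$.

\begin{proposition}\label{prop:cone}
The effective cone in $\Pic X\otimes\R$ is spanned by the classes of the
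divisors $D\in\cD$. The anticanonical class $\kappa$ lies in its interior.
\end{proposition}

\begin{proof}
Suppose that $W:=H^0(X,L)\subseteq k[Z]$ is non-zero, and let $W_0\ne0$ be
a weight space of $A$ in $W^N$. It is $P$-stable and $Pz_0$ is dense, so
evaluation at $z_0$ is a non-zero rational point of $W_0^*$. Its $M$-orbit
is closed by Proposition \ref{prop:KK}. Hence some homogeneous
$M$-invariant polynomial over $k$ of degree $d>0$ does not vanish at this
point. The polynomial defines a non-zero $P$-semiinvariant section of
$L^d$, whose divisor is supported on $X\setminus X^\circ$.

A suitable wedge product of $\dim X$ vector fields from the Lie algebra of
$P$ is a non-zero anticanonical section. It vanishes along each $D$, since
the vector fields are tangent to $D$. So $\kappa-\sum_DD$ is effective.
\end{proof}

Choose a number field $E\supseteq k$, Galois over $\Q$, which splits $G$,
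$H$ and $S$. We also require that a rational section of $P\to Y$ and all
geometric components of $X\setminus X^\circ$ are defined over $E$. Let
$\cP$ be the set of rational primes which split completely in $E$. We
discard finitely many of them whenever it is convenient. For each
$p\in\cP$, fix an embedding $E\to\Q_p$. It determines a place of $k$, again
denoted by $p$, with $k_p=\Q_p$.

For a geometric component $\Delta$ of $X\setminus X^\circ$, let $f_\Delta$
be the corresponding conjugate of some $f_D$. Let
$\cE_p(\Delta)\subseteq Z(\Z_p)$ be the set where $f_\Delta$ has valuation
one and the other $f_{\Delta'}$ are units. Finally, the functions
$-\log|\phi_D(r)|$ define a linear map $\fa_P\to\R^\cD$. Let $\fa_0$ be its
kernel.

\begin{lemma}\label{lem:local}\
\begin{enumerate}
\item For $p\in\cP$, the groups $P(k_p)$ and $G(k_p)$ are transitive on
$Y(k_p)$ and $Z^\bullet(k_p)$, respectively.
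\item The map $\fa_P\to\R^\cD$ is surjective. For $y\in Y(k_v)$, the image
of $P_y(k_v)$ in $\fa_P$ lies in $\fa_0$. It equals $\fa_0$ if $v=\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $P(k)$ and $G(k)$ are Zariski dense. So any point can be moved
into the domain of the section, which gives \textit{i)}. Part \textit{ii)}
follows from the exact sequence in Proposition \ref{prop:fibration}, since
$P_y(k_\infty)$ has open image in $(P_y/P_y')(k_\infty)$.
\end{proof}

\section{The mean value formula}\label{sec:mean}

By \eqref{eq:ut}, there is a gauge form $\omega$ on $Z$, and
$g^*\omega=\kappa(g)\omega$ for a $k$-character $\kappa$ of $G$. Its
restriction to $T$ is the anticanonical class. Put $\mu_v:=|\omega|_v$. The
Weil conjectures show that the number of points of $X$ modulo $v$ is
$q_v^{\dim X}(1+e_vq_v^{-1}+O(q_v^{-3/2}))$, where $e_v$ is the trace of
Frobenius on $\Pic X_\kq$ (see \cite{Pe1}). The term $e_v$ cancels against
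the point count of $T$. Hence
\begin{equation}\label{eq:vol}
\mu_v(Z(\cO_v))=1+O(q_v^{-3/2}),
\end{equation}
and $\mu:=\prod_v\mu_v$ is a Radon measure on $Z(\A)$.

We let $G(\A)$ act on measures by
$(g\cdot\rho)(\Phi):=|\kappa(g)|\int\Phi(gz)\,d\rho(z)$, so that $\mu$ is
fixed. Let $\nu_1$ and $\nu_1^\circ$ be the counting measures of
$Z^\bullet(k)$ and $Y(k)$. For $t\in T(\A)$, put
\[
\nu_t:=t^{-1}\cdot\nu_1,\qquad\nu_t^\circ:=t^{-1}\cdot\nu_1^\circ .
\]
We write $t\to\infty$ if $|D(t)|\to\infty$ for every $D\in\cD$.

\begin{theorem}\label{thm:HL}
For each $\Phi\in C_c(Z(\A))$, the numbers $\nu_t(\Phi)$ are bounded
uniformly in $t\in T(\A)$, and $\nu_t(\Phi)\to\mu(\Phi)$ as $t\to\infty$.
\end{theorem}

The proof will be completed in Section \ref{sec:A1}. We begin with the
statement on average.

\begin{proposition}\label{prop:mean}
Let $\Phi$ be a test function. Then
$\int_{[P']}(r\cdot\nu_t^\circ)(\Phi)\,dr$ is bounded uniformly in $t$ and
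tends to $\mu(\Phi)$ as $t\to\infty$.
\end{proposition}

\begin{proof}
Let $\omega_C$ be an invariant gauge form on $C$. Then
$\omega_a:=\omega/f^*\omega_C$ is a $P'$-invariant gauge form on $Y_a$. For
$a,c\in C(\A)$, put
\[
I_v(a_v):=\int_{Y_{a_v}(k_v)}\Phi_v\,|\omega_{a_v}|_v,\quad
I_\Phi(a):=\prod_vI_v(a_v),\quad J_\Phi(c):=\sum_{a\in C(k)}I_\Phi(ca).
\]
Thus $I_v$ is the density of $f_*(\Phi_v\mu_v)$ with respect to
$|\omega_C|_v$. The product converges by \eqref{eq:local} below.

We claim that, for $a\in C(k)$,
\begin{equation}\label{eq:weil}
\int_{[P']}\sum_{z\in Y_a(k)}\Phi(rz)\,dr=I_\Phi(a).
\end{equation}
If $Y_a(k)$ is empty, then so is $Y_a(\A)$, by Proposition
\ref{prop:fibration}. Otherwise we unfold as in \cite{We}. The group $P'$
and all stabilizers $P_z'$ are simply connected, so their Tamagawa numbers
are one \cite{Ko}. The left side is therefore the sum, over the
$P'(k)$-orbits in $Y_a(k)$, of the integrals of $\Phi\,|\omega_a|$ over the
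corresponding $P'(\A)$-orbits. For a simply connected group, $H^1$ vanishes
at the finite places, and $H^1(k,\cdot)$ maps bijectively to the product of
the archimedean $H^1$'s \cite[Ch.~6]{PR}. Apply this to $P_z'$ and $P'$.
It shows that each $P'(\A)$-orbit in $Y_a(\A)$ contains exactly one
$P'(k)$-orbit of rational points. This proves \eqref{eq:weil}.

For $r\in P(\A)$, a change of variables gives
\begin{equation}\label{eq:change}
|\kappa(r)|\,J_{\Phi\circ r}(c)=J_\Phi(\phi(r)c).
\end{equation}
So the integral in the proposition equals $J_\Phi(\phi(t)^{-1})$. Since
$|\phi_D(t)|=|D(t)|$, we have to show that $J_\Phi$ is bounded and tends to
$\mu(\Phi)$ when all $|c_D|\to0$.

Let $v\notin\Sigma$. The kernel of $\phi$ is connected, so
$P(\cO_v)\to C(\cO_v)$ is surjective by Lang's theorem. Hence $I_v$ is
$C(\cO_v)$-invariant, and we may regard it as a measure $m_v$ on the
lattice $C(k_v)/C(\cO_v)$. This lattice has a basis $(e_\fp)$ indexed by
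the primes $\fp\mid v$ of the fields $k_D$. We compare $m_v$ with the
probability measure
\[
m_v^0(n):=\prod_\fp(1-N\fp^{-1})\,N\fp^{-n_\fp},\qquad n_\fp\ge0.
\]
It is the image of the additive Haar measure of
$\prod_D\cO_{k_D}\otimes\cO_v$. If $N\fp=q_v$, then
$m_v(e_\fp)=q_v^{-1}+O(q_v^{-3/2})$ by the Lang--Weil estimate. All other
$n\ne0$ have total mass $O(q_v^{-2})$. Indeed, such a point either reduces
into the singular locus of $Z\setminus Y$, or meets its smooth locus to
order at least two. Together with \eqref{eq:vol}, this gives
\begin{equation}\label{eq:local}
\|m_v-m_v^0\|=O(q_v^{-3/2})
\end{equation}
in total variation. The measure $m_v^0$ has the convolution inverse
$\prod_\fp(\delta_0-N\fp^{-1}\delta_{e_\fp})/(1-N\fp^{-1})$, whose norm is
bounded. Therefore $m_v=\epsilon_v*m_v^0$ with
$\|\epsilon_v-\delta_0\|=O(q_v^{-3/2})$. It follows that
\[
\epsilon:=f_*(\Phi_\Sigma\mu_\Sigma)\otimes
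\bigotimes_{v\notin\Sigma}\epsilon_v
\]
defines a finite signed measure on $C(\A)$ of total mass $\mu(\Phi)$.

Let $\varphi\ge0$ be a smooth compactly supported function on
$C(k_\Sigma)$ with integral one, which is a product over $\cD$. Let $\Psi$
be the Schwartz--Bruhat function on $\prod_D\A_{k_D}$ which equals
$\varphi(a)/|a|$ at $\Sigma$ and the indicator function of the integers
elsewhere. It has additive integral one. By construction,
\[
\varphi*J_\Phi=\epsilon*J^0,\qquad J^0(c):=|c|\sum_{a\in C(k)}\Psi(ca).
\]
The function $J^0$ is a product over $\cD$. By Poisson summation, each
factor tends to $1$ as $|c_D|\to0$. Each factor vanishes for large $|c_D|$,
and is therefore bounded. By dominated convergence, $\varphi*J_\Phi$ is
bounded and tends to $\mu(\Phi)$.

It remains to remove $\varphi$. Given $\eta>0$, choose a neighborhood $U$
of $1$ in $P(k_\Sigma)$ and test functions $\Phi^\pm$ such that
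$\mu(\Phi^+-\Phi^-)<\eta$ and
\[
|\kappa(r)|\,\Phi^-\circ r\le\Phi\le|\kappa(r)|\,\Phi^+\circ r
\quad\text{for all }r\in U.
\]
Since $\phi(U)$ is a neighborhood of $1$, we may take $\varphi$ with
support in $\phi(U)^{-1}$. Then \eqref{eq:change} gives
$\varphi*J_{\Phi^-}\le J_\Phi\le\varphi*J_{\Phi^+}$.
\end{proof}

Since $[P']$ is compact, $\nu_t^\circ(\Phi)$ is at most the average of
$(r\cdot\nu_t^\circ)(\Phi^+)$ for a larger test function $\Phi^+$. So it is
bounded. Finitely many translates $\gamma_iY$ with $\gamma_i\in G(k)$ cover
$Z^\bullet$, and hence $\nu_t(\Phi)$ is bounded too. This is the first
assertion of Theorem \ref{thm:HL}.

For the second, we fix a sequence $t\to\infty$ along which $\nu_t$ and
$\nu_t^\circ$ converge, and call the limits $\nu$ and $\nu^\circ$. We have
to prove $\nu=\mu$. Passing to the limit, we obtain:

\begin{corollary}\label{cor:limit}\
\begin{enumerate}
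\item $\nu$ is $G(k)$-invariant and $\nu^\circ$ is $P(k)$-invariant.
\item $\nu-\nu^\circ$ is a positive measure supported on
$(Z\setminus Y)(\A)$.
\item $\nu\le\sum_i\gamma_i\cdot\nu^\circ$ whenever the sets $\gamma_iY$,
with $\gamma_i\in G(k)$, form a finite cover of $Z^\bullet$.
\item $\int_{[P']}r\cdot\nu^\circ\,dr=\mu$, and hence
$\int_{[P]}r\cdot\nu^\circ\,dr=\mu$.
\end{enumerate}
\end{corollary}

By \textit{iv)}, $\nu^\circ$-almost all $z$ have $z_v\in Y(k_v)$ for all
$v$. By \textit{iii)}, $\nu$-almost all $z$ have $z_v\in Z^\bullet(k_v)$
for all $v$.

\section{Rational factors}\label{sec:factors}

The goal of this section is the following result.

\begin{theorem}\label{thm:factor}
Let $\mathcal V$ be a $k$-variety with an action of $G/T$. Let $w$ be a
$G(k)$-equivariant Borel map from an invariant Borel subset of $Z(\A)$ to
$\mathcal V(k)$. Then $w(z)$ is a fixed point of $G$ for $\nu$-almost all
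$z$ in its domain.
\end{theorem}

The proof needs three lemmas. The first is a form of the
Tur\'an--Kubilius inequality.

\begin{lemma}\label{lem:TK}
Let $\Psi$ be a bounded measurable function on a countable product of
probability spaces. For $p\in\cP$, let $\cE_p$ be an event of probability
$\gg1/p$ in the factor with index $p$. Then
\[
\sum_{p\in\cP}\frac1p\,
\big|\mathbf E(\Psi\mid\cE_p)-\mathbf E(\Psi)\big|^2<\infty .
\]
\end{lemma}

\begin{proof}
The functions $1_{\cE_p}/\mathbf P(\cE_p)-1$ are pairwise orthogonal and
have squared norm $O(p)$. Apply Bessel's inequality.
\end{proof}

We apply this to $\prod_{v\notin\Sigma}Z(\cO_v)$ with the normalized
measures $\mu_v$. The events $\cE_p(\Delta)$ have probability $\sim1/p$.
The next lemma is related to the ergodicity of $\Q^*$ acting on the adeles;
compare \cite{Ne}.

\begin{lemma}\label{lem:ergodic}
Every $P(\A)^1$-invariant function $\theta\in L^\infty(Z(\A),\mu)$ is
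$P(\A)$-invariant. In particular, it does not depend on the coordinates
$z_p$ with $p\in\cP$.
\end{lemma}

\begin{proof}
We may assume that $\theta$ is invariant everywhere. For $a\in\fa_P$, put
$\theta_a(z):=\theta(rz)$, where $r\in P(\A)$ represents $a$. Suppose that
$z_\infty\in Y(k_\infty)$. By Lemma \ref{lem:local}, each element of
$\fa_0$ has a representative fixing $z$. So $\theta_a(z)$ depends only on
the image of $a$ in $\R^\cD$.

Let $\Phi$ be a test function. Then
$F(a):=\int\theta_a\Phi\,d\mu$ is a bounded function on $\R^\cD$. It is
uniformly continuous, since translation by $P(k_\infty)$ is continuous on
$L^1(\mu)$.

Fix $D\in\cD$, with basis vector $e_D\in\R^\cD$, and a geometric component
$\Delta$ of $D$. Write $z_p=rz_0$ with $r\in P(k_p)$. The class of $r$ in
$\R^\cD$ is $0$ if $z_p\in Y(\Z_p)$, and it is $(\log p)e_D$ if
$z_p\in\cE_p(\Delta)$. Therefore the mean of $\theta_a\Phi$ conditional on
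$z_p\in\cE_p(\Delta)$ equals the mean of $\theta_{a+(\log p)e_D}\Phi$
conditional on $z_p\in Y(\Z_p)$. The last event has probability
$1-O(1/p)$. So Lemma \ref{lem:TK} gives
\[
\sum_{p\in\cP}\frac1p\,\big|F(a+(\log p)e_D)-F(a)\big|^2<\infty
\quad\text{for every }a.
\]
Hence $F(a)$ is the limit of the means of $F(a+(\log p)e_D)$ over
$p\le e^n$ with weights $1/p$. By the prime number theorem for $\cP$ and
uniform continuity, this means that
\[
F(a)=\lim_{n\to\infty}\frac1{\log n}\int_1^nF(a+se_D)\,\frac{ds}s .
\]
The right side does not change if we add a multiple of $e_D$ to $a$. Thus
$F$ is constant for every $\Phi$, and $\theta_a=\theta$ almost everywhere.
The last assertion follows from Lemma \ref{lem:local} \textit{i)} and the
zero--one law.
\end{proof}

Let $W$ be a finite-dimensional representation of $P/T$ over $k$, with a
fixed basis. A vector $j\in W^S$ determines the equivariant morphism
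$\psi_j:Y\to W$, $rz_0\mapsto rj$.

\begin{lemma}\label{lem:pole}
Let $O\subseteq W$ be a closed $P$-orbit of positive dimension. There is
$c>0$ such that, for all large $p\in\cP$ and all $j\in(O\cap W^S)(k_p)$,
\[
\mu_p\{z\in Z(\Z_p)\cap Y(k_p)\mid\psi_j(z)\notin W(\Z_p)\}\ge c/p .
\]
\end{lemma}

\begin{proof}
If $j$ is not integral, then $\psi_j$ is not integral on
$P(\Z_p)z_0=Y(\Z_p)$. So assume that $j$ is integral.

For each geometric component $\Delta$ of $X\setminus X^\circ$, let
$W_\Delta\subseteq W^S\otimes E$ be the subspace of those $i$ for which
$\psi_i$ has no pole along $\Delta$. The maps $\psi_i$ descend to
$X^\circ$, and $X$ is smooth and projective. Hence
$\bigcap_\Delta W_\Delta=W^P\otimes E$, which is disjoint from $O$. For
large $p$, the same holds modulo $p$. So there is a $\Delta$ such that
$j\bmod p$ does not lie in the reduction of $W_\Delta$.

Choose, independently of $p$ and $j$, a basis $(j_i)$ of $W^S\otimes E$
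adapted to the filtration by pole order along $\Delta$. Thus
$\psi_{j_i}=f_\Delta^{-m_i}\vartheta_i$, where $\vartheta_i$ is regular
near a smooth dense open subset $\Delta^0$ of $\pi^{-1}(\Delta)$. For each
$m$, the restrictions $\vartheta_i|_{\Delta^0}$ with $m_i=m$ are linearly
independent. Write $j=\sum c_ij_i$. Some $c_i$ with $m_i>0$ is a unit, so
that $e:=\max_i(m_i-\operatorname{val}_pc_i)\ge1$.

Let $z\in\cE_p(\Delta)$ reduce to $\bar z\in\Delta^0$, and write
$f_\Delta(z)=ps$. Then
\[
p^e\psi_j(z)\equiv\sum_i(p^{e-m_i}c_i)\,\bar s^{-m_i}\vartheta_i(\bar z)
\pmod p .
\]
The right side is a non-zero map of bounded degree on
$\Delta^0\times\G_m$ over $\F_p$. So it vanishes only at a proportion
$O(1/p)$ of the $\F_p$-points. The pair $(\bar z,\bar s)$ is uniformly
distributed over these points. Hence $\psi_j$ is non-integral on at least
half of $\cE_p(\Delta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:factor}]
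Suppose that $\nu(w^{-1}(w_0))>0$ for a point $w_0$ which is not fixed by
$G$. The conjugates of $P$ generate $G$. So the $\gamma$ for which
$\gamma^{-1}w_0$ is not fixed by $P$ form a dense open subset of $G$. We
can choose the $\gamma_i$ in Corollary \ref{cor:limit} \textit{iii)} from
this subset. After translating $w_0$, we may thus assume that
$\nu^\circ(w^{-1}(w_0))>0$ and that $O:=Pw_0$ has positive dimension.

By Proposition \ref{prop:KK}, the orbit $O$ is affine. We embed it as a
closed subvariety of a representation $W$ of $P/T$. Restrict $\nu^\circ$ to
$w^{-1}(P(k)w_0)$, and let $m_0$ be the image of this measure under
$z\mapsto(w(z),z)$. Then
\[
m:=\int_{[P]}r_*m_0\,dr
\]
is a non-zero $P(\A)^1$-invariant measure on $O(\A)\times Z(\A)$. Its
projection to $Z(\A)$ is at most $\mu$. We denote points of this space by
$(\ell,z)$.

Let $p\in\cP$. By Lemma \ref{lem:local} \textit{ii)}, every element of
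$P_{z_p}(k_p)$ is the $p$-component of an element of $P(\A)^1$ which fixes
$z$. So by \eqref{eq:stab}, the conditional law of $\ell_p$ given $z$ is a
probability measure on $W(k_p)$ which is invariant under $P_{z_p}(k_p)$.
The group $P_{z_p}$ is $P(k_p)$-conjugate to $S$. It is therefore generated
by subgroups isomorphic to $\G_a$ or $\G_m$ over $k_p$. The non-trivial
orbits of $k_p$ or $k_p^*$ on $W(k_p)$ are locally closed and carry no
finite invariant measure. Hence $\ell_p$ is fixed by $P_{z_p}$ almost
everywhere; this is the usual argument for Borel's density theorem. In
other words,
\[
\ell_p=\psi_{j_p}(z_p)\quad\text{for a unique }j_p\in(O\cap W^S)(k_p).
\]

The sequence $j=(j_p)_{p\in\cP}$ is a $P(\A)^1$-invariant function of
$(\ell,z)$. For each Borel set $J$ of sequences, the restriction of $m$ to
$\{j\in J\}$ therefore projects to $\theta_J\mu$, with $\theta_J$ bounded
and $P(\A)^1$-invariant. By Lemma \ref{lem:ergodic}, $\theta_J$ does not
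depend on the $z_p$ with $p\in\cP$.

Restrict $m$ to a set of finite positive mass of the form
$z\in\Omega_\Sigma\times\prod_{v\notin\Sigma}Z(\cO_v)$, and normalize it.
We have shown that the $z_p$ with $p\in\cP\setminus\Sigma$ are independent
of $j$ and of each other, and that their laws are proportional to $\mu_p$.
Now condition on $j$. By Lemma \ref{lem:pole} and the Borel--Cantelli
lemma, almost surely $\ell_p$ is non-integral for infinitely many $p$. This
contradicts $\ell\in W(\A)$.
\end{proof}

\begin{corollary}\label{cor:equal}
We have $\nu=\nu^\circ$.
\end{corollary}

\begin{proof}
Let $f_0\in k[Z]$ be an equation of $Z\setminus Y$, and let $W$ be the
$G$-module it generates. The torus $T$ acts on $W$ by scalars. Fix
$p\in\cP$. For $z$ with $z_p\in Z^\bullet(k_p)$, put
$w(z):=\{F\in W\mid F(z_p)=0\}$. This is a rational point of a Grassmannian
of $W$. By the theorem, $w(z)$ is $G$-stable almost everywhere. Its
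elements then vanish on $Z^\bullet$, so $w(z)=0$. Thus $f_0(z_p)\ne0$
almost everywhere, and Corollary \ref{cor:limit} \textit{ii)} applies.
\end{proof}

This gives a bound which is uniform in the cusps. Put
$K^\Sigma:=\prod_{v\notin\Sigma}G(\cO_v)$.

\begin{corollary}\label{cor:bound}
Let $\Sigma$ be large enough, and let $\Phi_\Sigma\ge0$ be in
$C_c(Z(k_\Sigma))$. There is a constant $c$ such that
\[
(g\cdot\nu)(\Phi_\Sigma\otimes\Phi^\Sigma)\le c\,\mu^\Sigma(\Phi^\Sigma)
\]
for all $g\in G(\A)$ and all $K^\Sigma$-invariant Borel functions
$\Phi^\Sigma\ge0$.
\end{corollary}

\begin{proof}
By reduction theory \cite{Bor}, we may assume that $g\in\Omega_0A_0$. Here
$\Omega_0$ is a fixed compact set, and $A_0\subseteq A(k_\infty)$ is a set
on which the roots of $N$ are bounded. Let $\Omega_1\subseteq P'(\A)$ be a
compact set surjecting onto $[P']$. Then all sets $g\Omega_1g^{-1}$ lie in
one compact set $\Omega_\Sigma\times K^\Sigma$. Choose
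$\Phi^+_\Sigma\in C_c(Z(k_\Sigma))$, non-negative, with
$\Phi_\Sigma^+(yz)\ge\Phi_\Sigma(z)$ for all $y\in\Omega_\Sigma$. For
$r\in\Omega_1$, we get
\[
(g\cdot\nu)(\Phi_\Sigma\otimes\Phi^\Sigma)\le
(gr\cdot\nu)(\Phi^+_\Sigma\otimes\Phi^\Sigma).
\]
By Corollaries \ref{cor:limit} and \ref{cor:equal}, the mean of the right
side over $[P']$ is $\mu(\Phi_\Sigma^+\otimes\Phi^\Sigma)$.
\end{proof}

\section{Unipotent invariance}\label{sec:unipotent}

Write $G'=G_1\times G_2$, where $G_1$ is the product of those $k$-simple
factors to which $H'$ projects non-trivially. Then $G_z'\subseteq G_1$ for
all $z\in Z^\bullet$. We use the measure classification of Ratner
\cite{Ra} and Margulis--Tomanov \cite{MT} in the following arithmetic form.

\begin{theorem}[{\cite[Thm.~2]{To}}]\label{thm:ratner}
Let $\Gamma\subset G_1(k_\Sigma)$ be a $\Sigma$-arithmetic lattice, and let
$U\subseteq G_1(k_\Sigma)$ be generated by one-parameter unipotent
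subgroups. Every ergodic $U$-invariant probability measure on
$G_1(k_\Sigma)/\Gamma$ is the invariant measure on a closed orbit
$gL^*\Gamma$. Here $L^*$ has finite index in $L(k_\Sigma)$ for a connected
$k$-subgroup $L\subseteq G_1$, and $U\subseteq gL^*g^{-1}$.
\end{theorem}

\begin{proposition}\label{prop:G1}
The measure $\nu$ is $G_1(\A)$-invariant.
\end{proposition}

\begin{proof}
Fix $p\in\cP$, and let $z_p\in Z^\bullet(k_p)$. The group $G_{z_p}'$ is
split, by Lemma \ref{lem:local}. So its one-parameter unipotent subgroups
generate a Zariski dense subgroup $U_z\subseteq G'_{z_p}(k_p)$. Let $L(z)$
be the smallest $k$-subgroup of $G_1$ with $U_z\subseteq L(z)(k_p)$. It is
connected, and $z\mapsto\operatorname{Lie}L(z)$ is a $G(k)$-equivariant
Borel map to the rational points of Grassmannians. By Theorem
\ref{thm:factor}, $L(z)$ is normal in $G$ almost everywhere. It projects
non-trivially to every $k$-simple factor of $G_1$. Hence
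\begin{equation}\label{eq:L}
L(z)=G_1\quad\text{for $\nu$-almost all }z.
\end{equation}

Consider the $G_1(\A)$-invariant measure
$m:=\int_{[G_1]}\delta_g\otimes(g\cdot\nu)\,dg$ on $[G_1]\times Z(\A)$. Its
projection $\bar m$ to $Z(\A)$ is a Radon measure, by Corollary
\ref{cor:bound}. By \eqref{eq:stab}, almost every conditional measure $m^z$
is $U_z$-invariant. By \eqref{eq:L}, the group $g_p^{-1}U_zg_p$ lies in no
proper $k$-subgroup of $G_1$, for $m^z$-almost all $g$.

Let $\Sigma\ni p$. By strong approximation, the quotient of $[G_1]$ by
$K^\Sigma\cap G_1(\A)$ has the form $G_1(k_\Sigma)/\Gamma$. Apply Theorem
\ref{thm:ratner} to the ergodic components of the image of $m^z$. At each
point $y$ of $gL^*\Gamma$, the group $y^{-1}U_zy$ lies in a
$\Gamma$-conjugate of $L$. So $L=G_1$ for almost all components. Then $L^*$
contains $G_1(k_p)$, which has no proper subgroup of finite index. Since
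$G_1(k_p)\Gamma$ is dense, the component is the Haar measure.

As $\Sigma$ is arbitrary, $m^z$ is the Haar measure of $[G_1]$. Therefore
$g\cdot\nu=\bar m$ for almost all $g$, and by continuity for all $g$.
\end{proof}

\section{\texorpdfstring{Factors of type $\mathsf A_1$}{Factors of type A1}}
\label{sec:A1}

We turn to $G_2$. The image of $H$ in $\hat G:=G/G_1$ is a torus.

\begin{lemma}\label{lem:A1}
All geometric simple factors of $G_2\ad$ are isomorphic to $PGL_2$. For
each of them there is a cocharacter $\lambda:\G_m\to H_E$ whose projection
to $G_2\ad$ is a closed embedding into this factor.
\end{lemma}

\begin{proof}
We first show that the image $\hat B$ of $P_0$ in $\hat G$ is a Borel
subgroup. This is clear in case (b). In case (a), all $k$-simple factors of
$G_2$ are isotropic, and a torus has a dense orbit on
$G_2/(P\cap G_2)$. A proper parabolic subgroup of a simple group of rank
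$n$ has codimension at least $n$. Equality holds only for the stabilizer of
a line or a hyperplane in type $\mathsf A_n$. Since $P$ is conjugate to its
opposite, all geometric factors of $G_2$ have rank one, and $\hat B$ is a
Borel subgroup.

Let $z$ be a geometric point of the open $P_0$-orbit, and let $\hat H$ be
the image of $G_z$ in $\hat G$. This torus has a dense orbit on the flag
variety of $G_2$. By counting dimensions, all factors are of type
$\mathsf A_1$, and $\hat H$ maps onto a maximal torus of $G_2\ad$. Let $Q$
be the kernel of this map. A Borel subgroup of $PGL_2$ acts freely on its
open orbit in $PGL_2/\G_m$, so $Q=\hat B\cap\hat H$.

The fibers of $Z^\bullet\to\hat G/\hat H$ are $G_1$-orbits, hence
irreducible. The rational section from \eqref{eq:setup} lifts this map to a
rational map into the finite cover $\hat B/Q^0$ of the open subset
$\hat B/Q$. This cover must have degree one, so $Q$ is connected.

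By Proposition \ref{prop:fibration}, the kernel of $G_z\to\hat H$ is the
connected group $G_z'$. Thus a maximal torus of $G_z$ maps onto a maximal
torus of $G_2\ad$ with connected kernel, and all cocharacters lift. By
conjugation, the same holds for an $E$-split maximal torus of $H$.
\end{proof}

\begin{proposition}\label{prop:G2}
The measure $\nu$ is invariant under $G_0(\A)$ for each $k$-simple factor
$G_0$ of $G_2$.
\end{proposition}

\begin{proof}
Choose a factor $SL_2$ of $(G_0)_E$, with coroot $\alpha^\vee$, and let
$\lambda$ be as in the lemma. Let $\xi_0,\eta_0\in\mathbf P^1$ be the fixed
points of $\lambda$. Then $gz_0\mapsto(g\xi_0,g\eta_0)$ descends to a
non-constant morphism $(\xi,\eta)$ from $X^\bullet_E$ to the complement of
the diagonal in $\mathbf P^1\times\mathbf P^1$. This complement is affine,
and $X$ is projective. So some component $\Delta$ of
$X\setminus X^\bullet$ of codimension one is mapped into the diagonal. By
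the Lang--Weil estimate, the set
\[
\cE_p:=\{z\in Z(\Z_p)\cap Z^\bullet(k_p)\mid\xi(z)\equiv\eta(z)\bmod p\}
\]
has measure $\gg1/p$ for $p\in\cP$.

Fix a test function $\Phi$. By Corollary \ref{cor:bound},
$F(x):=(x\cdot\nu)(\Phi)$ is a bounded continuous function on $G(\A)/G(k)$.
It is left invariant under $K^\Sigma$ and, by Proposition \ref{prop:G1},
under $G_1(\A)$. Put $\bar F(x):=\int_{[G_0]}F(xy)\,dy$. Let $\Omega$ be
the preimage in $G(\A)/G(k)$ of a closed ball in $\fa_G$. It has finite
volume. Put $\varphi:=(F-\bar F)1_\Omega$. Then
$\langle F,\varphi\rangle=\|\varphi\|_2^2$, so it suffices to show that
$\langle F,\varphi\rangle=0$.

Let $p\in\cP\setminus\Sigma$ and $K:=G(\Z_p)$. For $z\in Z^\bullet(k_p)$,
define $F_z$ like $F$, with $\Phi_p$ replaced by the multiple of $1_{Kz}$
which has the same integral. By Corollary \ref{cor:bound}, $|F_z|\le c$
with $c$ independent of $p$ and $z$. By the same corollary, the
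$K^\Sigma$-invariant functional
\[
\Phi^\Sigma\mapsto
\int\varphi(x)\,(x\cdot\nu)(\Phi_\Sigma\otimes\Phi^\Sigma)\,dx
\]
has a bounded density with respect to $\mu^\Sigma$. We apply Lemma
\ref{lem:TK} to this density. It shows that $\langle F,\varphi\rangle$ is
the limit, along a sequence of primes, of the mean of
$\langle F_z,\varphi\rangle$ over $z\in\cE_p$. So it is enough to prove
\begin{equation}\label{eq:goal}
\sup_{z\in\cE_p}|\langle F_z,\varphi\rangle|\to0\quad\text{as }p\to\infty .
\end{equation}

Put $\hat K:=G_1(k_p)K$. This is the preimage of $\hat G(\Z_p)$. The
$K$-average of $x\cdot\nu$ is $\hat K$-invariant, and $\hat Kz$ is open.
Hence $F_z$ depends only on $\hat Kz$. Put $g:=\lambda(p)$. From the
definition of $F_z$, we obtain
\begin{equation}\label{eq:hecke}
\int_KF_{g\sigma z'}(x)\,d\sigma=\int_KF_{z'}(g^{-1}\sigma x)\,d\sigma
\quad\text{for all }z'\in Z^\bullet(k_p).
\end{equation}

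We claim that for each $z\in\cE_p$ there is a $z'$ such that
$g\sigma z'\in\hat Kz$ for a proportion at least $(p-1)/(p+1)$ of all
$\sigma\in K$. Consider the tree of $PGL_2(\Q_p)$, with base vertex $o$.
The geodesic from $\xi(z)$ to $\eta(z)$ avoids $o$. Let $o'$ be the
neighbor of $o$ in the direction of this geodesic. Choose
$\sigma_0\in SL_2(\Z_p)$ with $\sigma_0go=o'$, and put
$z':=(\sigma_0g)^{-1}z$. Then
\[
g\sigma z'=y_\sigma^{-1}z,\qquad y_\sigma:=\sigma_0g\sigma^{-1}g^{-1},
\]
and $y_\sigma o$ is uniformly distributed over the $p+1$ neighbors of $o'$.

By Lemma \ref{lem:local}, the stabilizer of $z$ contains a
$G(k_p)$-conjugate $\lambda_z$ of $\lambda$. The group
$\lambda_z(\Z_p^*)$ is transitive on the vertices which have a given
distance from the geodesic and a given nearest point on it. So at least
$p-1$ neighbors of $o'$ have the form $ho$ with $h\in\lambda_z(\Z_p^*)$. If
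$y_\sigma o=ho$, then $h^{-1}y_\sigma$ has integral image in each factor of
$G_2\ad$ and in $G/G'$. Since $\hat G\to G_2\ad\times G/G'$ is finite, we
get $h^{-1}y_\sigma\in\hat K$. Then
$y_\sigma^{-1}z\in\hat Kh^{-1}z=\hat Kz$, which proves the claim.

Put $\varphi_p(x):=\int_K\varphi(g\sigma x)\,d\sigma$. The functions
$F_{z'}$ and $\varphi$ are left $K$-invariant. So the claim and
\eqref{eq:hecke} give
\[
|\langle F_z,\varphi\rangle|\le|\langle F_{z'},\varphi_p\rangle|+O(1/p)
\le c\,\|\varphi_p\|_1+O(1/p).
\]
The support of $\varphi_p$ lies in a translate of $\Omega$, so
$\|\varphi_p\|_1\ll\|\varphi_p\|_2$. Moreover, $g\sigma g^{-1}$ lies in
$\hat K$ for a proportion $1/(p+1)$ of all $\sigma$, and in
$\hat K\alpha^\vee(p)\hat K$ otherwise. Therefore
\[
\|\varphi_p\|_2^2=\tfrac1{p+1}\|\varphi\|_2^2+
\tfrac p{p+1}\langle\alpha^\vee(p)\varphi,\varphi\rangle .
\]
Now $\varphi$ has mean zero on each $G_0(\A)$-orbit. Since $G_0$ is
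$k$-simple and simply connected, the matrix coefficients of functions of
mean zero in $L^2([G_0])$ vanish at infinity on $G_0(\A)$
\cite[Cor.~1.12]{GMO}. Apply this on each orbit and use dominated
convergence. We get $\langle\alpha^\vee(p)\varphi,\varphi\rangle\to0$, and
\eqref{eq:goal} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HL}]
By Propositions \ref{prop:G1} and \ref{prop:G2}, the measure $\nu$ is
invariant under $G'(\A)\supseteq P'(\A)$. Corollaries \ref{cor:limit} and
\ref{cor:equal} now give $\nu=\int_{[P']}r\cdot\nu^\circ\,dr=\mu$.
\end{proof}

\section{Points of bounded height}\label{sec:height}

We recall Peyre's constant \cite{Pe1,Pe2}. Let $V:=\Hom(\Pic X,\R)$, of
dimension $b$, with the Lebesgue measure normalized by
$\Hom(\Pic X,\Z)$. Let $\Lambda\subseteq V$ be the dual of the effective
cone. Then
\[
\alpha:=\frac1{(b-1)!}\int_\Lambda e^{-\langle\kappa,u\rangle}\,du,\qquad
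\beta:=\#H^1(k,\Pic X_\kq).
\]
Fix an adelic metric on the anticanonical bundle, with height $\mathsf H$
and local measures $\tau_v$ on $X(k_v)$. Let $L(s)=\prod_vL_v(s)$ be the
Artin $L$-function of $\Pic X_\kq$, with $L_v=1$ at the archimedean places.
Let $L^*$ be its leading coefficient at $s=1$. The Tamagawa measure is
$\tau:=L^*\prod_vL_v(1)^{-1}\tau_v$. We write $X(\A)^{\Br}$ for the set of
adelic points orthogonal to the algebraic Brauer group. By Theorem
\ref{thm:manin} below, it equals the closure of $X(k)$.

Extend $\kappa$ to a basis of $\Pic X\otimes\Q$ consisting of adelically
metrized line bundles. Their logarithmic heights define a map
$h:X(k)\to V$ with $\langle\kappa,h\rangle=\log\mathsf H$.

\begin{theorem}\label{thm:multi}
Let $X$ be admissible, and let $\varphi\in C_c(X(\A)\times V)$. Then
\[
e^{-\langle\kappa,u\rangle}\sum_{x\in X^\bullet(k)}\varphi(x,h(x)-u)
\]
is bounded for $u\in V$. As $u\in\Lambda$ moves away from the boundary of
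$\Lambda$, it tends to
\[
\beta\int_{X(\A)^{\Br}\times V}\varphi(x,v)\,e^{\langle\kappa,v\rangle}\,
d\tau(x)\,dv .
\]
\end{theorem}

\begin{proof}
Up to isomorphism, only finitely many universal torsors $Z$ have adelic
points. The sets $\pi(Z(k))$ form a partition of $X(k)$, and the sets
$\pi(Z(\A))$ cover $X(\A)^{\Br}$ \cite[\S6.1]{Sk}. Each point of
$X(\A)^{\Br}$ is covered exactly $\#\ker^1(k,T)$ times, where $\ker^1$ is
the group of everywhere locally trivial classes in $H^1$.

Fix such a torsor. The metrics lift $h$ to a continuous map $Z(\A)\to V$
with $h(tz)=h(z)+u(t)$, where $\langle L,u(t)\rangle=\log|L(t)|$. The map
$(\pi,h):Z(\A)/T(k)\to X(\A)\times V$ is proper. So there is a function
$\Phi\in C_c(Z(\A))$ with
$\varphi(\pi(z),h(z))=\sum_{\gamma\in T(k)}\Phi(\gamma z)$. If $u=u(t)$,
then the contribution of $Z$ to the expression in the theorem is
$\nu_t(\Phi)$. By Proposition \ref{prop:cone}, the distance of
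$u\in\Lambda$ from the boundary tends to infinity if and only if
$t\to\infty$. So Theorem \ref{thm:HL} gives the bound, and it shows that
the contribution tends to $\mu(\Phi)$.

Locally, $\mu_v$ is the product of $\tau_v$, the measure $|\omega_T|_v$ of
an invariant gauge form on $T$, and the anticanonical norm. The Tamagawa
measure of $T$ is $(L^*)^{-1}\prod_vL_v(1)|\omega_T|_v$, so its convergence
factors cancel those of $\tau$. Hence
\[
\mu(\Phi)=\tau(T)\int_{\pi(Z(\A))\times V}\varphi(x,v)\,
e^{\langle\kappa,v\rangle}\,d\tau(x)\,dv .
\]
Here $\tau(T)$ is the Tamagawa number, which equals $\beta/\#\ker^1(k,T)$
by Ono's formula \cite{On}. Now sum over $Z$.
\end{proof}

\begin{theorem}\label{thm:manin}
Let $X$ be an admissible smooth projective $k$-spherical variety. Then, for
every continuous function $\varphi$ on $X(\A)$,
\[
\lim_{B\to\infty}\frac1{B(\log B)^{b-1}}
\sum_{x\in X^\bullet(k),\ \mathsf H(x)\le B}\varphi(x)=
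\alpha\,\beta\int_{X(\A)^{\Br}}\varphi\,d\tau .
\]
In particular, \eqref{eq:manin} holds.
\end{theorem}

\begin{proof}
We may assume $\varphi\ge0$. Denote the sum by $N(B)$. Let $\psi\ge0$ be in
$C_c(V)$, with integral one and with support in
$\{|\langle\kappa,v\rangle|\le\epsilon\}$. Put
$\mathsf S(u):=\sum_{x\in X^\bullet(k)}\varphi(x)\psi(h(x)-u)$. Then
\begin{equation}\label{eq:sandwich}
N(e^{-\epsilon}B)\le
\int_{\langle\kappa,u\rangle\le\log B}\mathsf S(u)\,du\le N(e^\epsilon B).
\end{equation}

Finitely many translates $\gamma X^\circ$ with $\gamma\in G(k)$ cover
$X^\bullet$. On each of them, $\langle D,h\rangle$ is bounded below for all
$D\in\cD$, since $\gamma D$ is an effective divisor in the class of $D$. By
Proposition \ref{prop:cone}, $\mathsf S$ therefore vanishes outside a
bounded neighborhood of $\Lambda$. The same proposition shows that $\kappa$
is positive on $\Lambda\setminus\{0\}$, whence
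\[
\int_{u\in\Lambda,\ \langle\kappa,u\rangle\le\log B}
e^{\langle\kappa,u\rangle}\,du\sim\alpha\,B(\log B)^{b-1}.
\]
The same integral over a bounded neighborhood of the boundary of $\Lambda$
has smaller order. By Theorem \ref{thm:multi}, the middle term of
\eqref{eq:sandwich}, divided by $B(\log B)^{b-1}$, thus tends to
\[
\alpha\,\beta\int_{X(\A)^{\Br}}\varphi\,d\tau\cdot
\int_V\psi(v)\,e^{\langle\kappa,v\rangle}\,dv .
\]
The last factor lies between $e^{-\epsilon}$ and $e^\epsilon$. Now let
$\epsilon\to0$.
\end{proof}

\begin{remark}\label{rem:order}
Sections \ref{sec:torsor} and \ref{sec:mean} use only the rational section
of $P\to X^\circ$. Since $[P']$ is compact, Proposition \ref{prop:mean}
also bounds $\nu_t(\Phi^+)$ from below as $t\to\infty$, if $\Phi^+$ is
large enough. So without any condition on the anisotropic factors, the
argument above shows that the left side of \eqref{eq:manin} lies between
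two positive multiples of $B(\log B)^{b-1}$ for large $B$.
\end{remark}

\begin{examples}\label{ex}
Theorem \ref{thm:manin} applies to every smooth projective equivariant
compactification of each of the following spaces.

\textit{i)} Any connected reductive $k$-group $L$, acted on by
$L\times L$. The generic Borel stabilizer is a maximal torus, so (b) holds.

\textit{ii)} Any form with a rational point of $GL_{2n}/Sp_{2n}$, of
$GL_{m+n}/(GL_m\times GL_n)$, or of $(SO_{n+1}\times SO_n)/SO_n$. Again (b)
holds. The acting group may be anisotropic.

\textit{iii)} The spaces $G/N$ and $G/AN$, where $G\ad$ has no anisotropic
factor. The generic stabilizer in $P$ is trivial or equal to $A$, so (a)
holds. A generic Borel orbit in $G/N$ has codimension equal to the number
of positive roots of $M$, which can be arbitrarily large.

\textit{iv)} The spaces $GL_n(\mathsf D)/GL_{n-1}(\mathsf D)$ with $n\ge2$
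(see \cite[\S4]{KK}) and $GL_2(\mathsf D)^3/GL_2(\mathsf D)$, where
$\mathsf D$ is a central division algebra over $k$. Over $\kq$, the generic
stabilizer in $P$ is an extension of a product of general linear groups by
a unipotent group. Its torsors are locally trivial, so (a) holds. These
spaces are not spherical over $\kq$ unless $\mathsf D=k$.
\end{examples}

\end{document}
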